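\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\mC}{\operatorname{mC}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Rational curves in flag varieties, Macdonald polynomials\\
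and quantum Knizhnik--Zamolodchikov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple group $G$, we prove that the Macdonald polynomial
$P_\lambda(q,t)$ is the sum over all degrees of the equivariant
$\chi_y$-genera, twisted by $\cO(\lambda)$, of the spaces of maps
$\PP^1\to G/P$. The local motivic Chern classes of the same spaces form
a fundamental solution of Cherednik's quantum Knizhnik--Zamolodchikov
equations. For Lagrangian Grassmannians, these are the equations of a
six-vertex model with two non-triangular boundaries. Passing to
intersection cohomology, we extend the Braverman--Finkelberg--Shiraishi
formula for Macdonald polynomials from $SL_N$ to all $G$, which proves a
finite-dimensional form of their conjecture.
\end{abstract}

\section{Introduction}

The quantum Knizhnik--Zamolodchikov (qKZ) equations of type $A$ are
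solved by $q$-hypergeometric integrals of trigonometric weight functions
\cite{TV}. The weight functions represent $K$-theoretic stable envelopes
\cite{RTV}, or equivalently motivic Chern classes of Schubert cells
\cite{FRW,AMSS}. Their integrals count quasimaps from $\PP^1$ to cotangent
bundles of flag varieties \cite{Ok,AO}.

The scalar counterpart of these results concerns Macdonald polynomials.
Following the cohomological work of Negu\c t \cite{Ne}, Braverman,
Finkelberg and Shiraishi \cite{BFS} obtained the Macdonald polynomials of
$SL_N$ as limits of Euler characteristics of twisted differential forms
on Laumon spaces, which are small resolutions of quasimap spaces. They
conjectured an extension to other groups, with a perverse extension of
the differential forms in place of the resolution.

Outside type $A$, the qKZ equations were defined by Cherednik \cite{Ch},
but the quiver presentation of the flag variety and the Laumon resolution
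are no longer available. Geometric results are known in three limits.
At $t=0$, functions on quasimap spaces give $q$-Whittaker functions
\cite{GL,BF,Ka1}. At $q=0$, twisted $\chi_y$-genera of flag varieties give
Hall--Littlewood polynomials \cite{MNS2}. The differential limit is the
quantum cohomology of $T^*(G/P)$ \cite{BMO,CCCL}. On the lattice side,
Motegi \cite{Mo} recently constructed weight functions of types $B$ and
$C$ from a six-vertex model with a triangular boundary, and found that
they agree only in part with motivic Chern classes.

Here we treat all groups with both parameters present. Instead of
resolving the quasimap space, we take the motivic Chern class of the open
space $M_d$ of maps $\PP^1\to G/P$ of degree $d$. We prove three theorems.
\begin{itemize}
\item For $\lambda$ ample on $G/P$, we have the Borel--Weil type formula
\[
P_\lambda(q,t)=\sum_d\chi_t(M_d,\lambda),
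\]
where $\chi_t$ is the twisted equivariant $\chi_y$-genus at $y=-t$.
Fixing the value of the map at $0$ gives the nonsymmetric Macdonald
polynomial $E_\lambda$ (Theorem~\ref{thm:global}).
\item The local classes of these spaces, with Schubert conditions at $0$
and $\infty$, form a fundamental solution of the qKZ equations. Its
initial term is the matrix of motivic Chern classes of Schubert cells
(Theorem~\ref{thm:local}).
\item The limit formula of \cite{BFS} holds for every $G$, with the graded
de Rham complex of the intersection cohomology Hodge module in place of
the differential forms on Laumon space (Theorem~\ref{thm:IC}).
\end{itemize}

The main step is an exchange relation for each affine simple reflection,
whose coefficients are six-vertex weights. It combines two known ideas.
One is to regard spaces of curves as Richardson varieties in the
semi-infinite flag manifold \cite{FFKM,Ka2}. The other is the left action
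of Demazure--Lusztig operators on motivic Chern classes \cite{MNS1}.
We then use Newton polytope bounds, in the manner of \cite{FRW}, to show
that the relation can be summed over all degrees.

Section~2 contains the definitions, the statements and the exchange
relation, and describes the case of types $B$ and $C$. The first two
theorems are proved in Section~3 and the third in Section~4. Section~5
discusses their scope. The known results that we use are stated in
Appendix~A.

\section{Six-vertex weights and spaces of rational curves}

\subsection{$R$-matrix and Hecke operators}

Let $G$ be a simple simply connected complex group with maximal torus
$T$, weight lattice $\Lambda$, coroot lattice $Q^\vee$ and Weyl group $W$.
Write $\alpha_i,\omega_i$ $(1\le i\le r)$ for the simple roots and
fundamental weights, and $\theta$ for the highest root. Let $\rho$ and
$\rho^\vee$ be the half sums of the positive roots and coroots. Put
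\[
\alpha_0=\delta-\theta,\qquad \alpha_0^\vee=-\theta^\vee,\qquad e^\delta=q .
\]
The group $W_\af=\langle s_0,\dots,s_r\rangle$ acts on
$\Lambda\oplus\Z\delta$ and fixes $\delta$. It contains the translations
$\tau_\nu\mu=\mu-\pr\mu\nu\delta$ for $\nu\in Q^\vee$. We set
\begin{equation}\label{eq:DL}
c(\gamma)=\frac{1-te^\gamma}{1-e^\gamma},\qquad
\cT_i=c(\alpha_i)s_i+c(-\alpha_i)-1\qquad(0\le i\le r).
\end{equation}
Note that $c(\gamma)+c(-\gamma)=1+t$.

Let $B$ be the Borel subgroup of the \emph{negative} roots, $B^+$ its
opposite, and $X=G/P$ with $P\supset B$. The characters of $P$ form a
lattice $\Lambda_P=\bigoplus_{j\in J}\Z\omega_j$. A weight in $\Lambda_P$
is \emph{ample} if all its coefficients are positive. For $v\in W/W_P$,
put $C_v=BvP/P$ and $C^v=B^+vP/P$. Thus $C_e$ is a point and $C^e$ is
open. We regard $H_2(X,\Z)$ as the quotient of $Q^\vee$ dual to
$\Lambda_P$, and write $d_j=\pr{\omega_j}d$.

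Our matrices are indexed by
\[
\cW=W/W_P\times H_2(X,\Z).
\]
We abbreviate $(v,0)$ to $v$. For $x=(v,\beta)$ and $\lambda\in\Lambda_P$, put
\[
x+\gamma=(v,\beta+\gamma),\qquad x\lambda=v\lambda+\pr\lambda\beta\delta .
\]
The rule $(gx)\lambda=g(x\lambda)$ defines an action of $W_\af$ on $\cW$,
which commutes with the shifts $x\mapsto x+\gamma$. We call $x$
\emph{$i$-positive}, \emph{$i$-neutral} or \emph{$i$-negative} according
to the sign of $\pr{x\lambda}{\alpha_i^\vee}$ for ample $\lambda$.

Define
\begin{align}
R(\xi)&=\frac1{1-t\xi}
\begin{pmatrix}1-t&1-\xi\\ t(1-\xi)&(1-t)\xi\end{pmatrix},\label{eq:R}\\
\widetilde R(\xi)&=\frac1{1-t\xi}
\begin{pmatrix}(1-t)\xi&1-\xi\\ t(1-\xi)&1-t\end{pmatrix}.\notag
\end{align}
We have $R(\xi)R(\xi^{-1})=1$, and both rows of $\widetilde R$ sum to $1$.
Let $R_i(\xi)$ be the block diagonal $\cW\times\cW$ matrix with block
$R(\xi)$ on the ordered pair $(x,s_ix)$ for each $i$-positive $x$, and
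block $1$ at each $i$-neutral $x$. Define $\widetilde R_i(\xi)$ likewise.
When the argument is omitted, it is $e^{\alpha_i}$.

Suppose that a column vector $\phi=(\phi_x)$ satisfies $s_i\phi=R_i\phi$,
with $s_i$ acting on the entries. Row $x$ of this equation reads
\begin{equation}\label{eq:Hecke}
\cT_i\phi_x=
\begin{cases}
\phi_{s_ix}&\text{if $x$ is $i$-positive},\\
t\phi_x&\text{if $x$ is $i$-neutral}.
\end{cases}
\end{equation}

For $\nu\in Q^\vee$, choose a reduced word and put
\begin{equation}\label{eq:word}
\tau_\nu=s_{i_l}\cdots s_{i_1},\qquad
\gamma_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}.
\end{equation}
If $\nu$ is dominant, the $\gamma_k$ are the roots $\alpha+n\delta$ with
$\alpha>0$ and $0\le n<\pr\alpha\nu$. Every step of the chain
\begin{equation}\label{eq:chain}
e,\quad s_{i_1}e,\quad s_{i_2}s_{i_1}e,\quad\dots,\quad \tau_\nu e=e-\nu
\end{equation}
then starts at an element that is positive or neutral for the reflection
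applied to it. For $P=B$, all steps are positive.

\subsection{Spaces of maps and their characters}

Let $V_j$ be the irreducible $G$-module of lowest weight $-\omega_j$, so
that $X\subset\prod_{j\in J}\PP(V_j)$. Let $u$ be the coordinate on
$\PP^1$. The torus $\bT=T\times\C^\times$ acts on $V_j[u^{\pm1}]$, where
$u$ has weight $-\delta$. The variety $M_d$ of maps $f:\PP^1\to X$ of
degree $d$ is a locally closed subset of
\[
\cP_d=\prod_{j\in J}\PP\bigl(V_j\otimes\C[u]_{\le d_j}\bigr)
\subset\cP=\prod_{j\in J}\PP\bigl(V_j[u^{\pm1}]\bigr).
\]
For $\lambda=\sum\lambda_j\omega_j\in\Lambda_P$, let
$\cO(\lambda)=\boxtimes_j\cO(\lambda_j)$. Each computation on $\cP$ below
takes place in a finite-dimensional product of projective subspaces.

We identify $x=(v,\beta)\in\cW$ with the point of $\cP$ whose $j$-th
component is $u^{\beta_j}$ times a vector of weight $-v\omega_j$. It is an
isolated $\bT$-fixed point, and $\cO(\lambda)$ has character
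$e^{x\lambda}$ there. Let $\mC$ be the $\bT$-equivariant motivic Chern
class with $y=-t$; see Appendix~A.

\begin{Definition}
For a $\bT$-stable finite-dimensional constructible set $Y\subset\cP$, put
\[
\chi_t(Y,\lambda)=\chi\bigl(\cP,\mC(Y)\otimes\cO(\lambda)\bigr),\qquad
\loc_xY=\frac{\mC(Y)|_x}{\lambda_{-1}(T^*_x\cP)} .
\]
\end{Definition}

Neither expression depends on the finite-dimensional truncation. Suppose
that $Y$ is smooth and that $\overline Y\to\cP$ is a smooth equivariant
compactification with simple normal crossing boundary $D$. Then
\begin{equation}\label{eq:log}
\chi_t(Y,\lambda)=\sum_p(-t)^p\,
\chi\bigl(\overline Y,\Omega^p(\log D)(-D)\otimes\cO(\lambda)\bigr).
\end{equation}

For $x=(v,\beta)$ and $y=(w,\beta+d)$, set
\[
M(x,y)=\{f\in M_d: f(0)\in C_v,\ f(\infty)\in C^w\}.
\]
We embed it in $\cP$ by multiplying the $j$-th component by $u^{\beta_j}$.
Define
\begin{gather*}
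\sM(x,y)=\mC(M(x,y)),\qquad \sE(x,y)=\chi_t(M(x,y),\lambda),\\
S(x,y)=\loc_yM(x,y).
\end{gather*}
By construction,
\begin{equation}\label{eq:shift}
\sE(x+\gamma,y+\gamma)=q^{\pr\lambda\gamma}\sE(x,y),\qquad
S(x+\gamma,y+\gamma)=S(x,y).
\end{equation}

\subsubsection{Global characters}

Let $P_\lambda$ and $E_\lambda$ be the monic symmetric and nonsymmetric
Macdonald polynomials of $G$, as in Appendix~A.

\begin{thm}\label{thm:global}
Let $\lambda$ be ample on $X=G/P$. The following sums converge
$q$-adically, and
\begin{align}
\sum_d\chi_t(M_d,\lambda)&=P_\lambda,\label{eq:P}\\
\sum_d\chi_t\bigl(\{f\in M_d:f(0)\in C_v\},\lambda\bigr)&=\cT_vE_\lambda .
\label{eq:E}
\end{align}
Here $v$ is a minimal representative of its coset in $W/W_P$.
\end{thm}

Each dominant weight is ample on exactly one $G/P$, so \eqref{eq:P} gives
all the $P_\lambda$.

\medskip\noindent\textbf{Example.}
Take $X=\PP^{N-1}$ and $\lambda=2\omega_1$. Removing the common factor of
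the components gives $\cP_d=\bigsqcup_kM_{d-k}\times\PP^k$. Bott's formula
on the projective spaces $\cP_d$ and $\PP^k$ then yields
\[
\sum_dz^d\chi_t(M_d,\lambda)=s_{(2)}+\frac{qz-t}{1-qtz}\,s_{(1,1)}
\]
in terms of Schur polynomials. At $z=1$, this is $P_{(2)}$.

\subsubsection{Local characters}

For the local series, let $0<|q|<1$ and put $z^d=\prod_jz_j^{d_j}$. Define
\begin{equation}\label{eq:Psi}
\Gamma_y=\prod_\gamma c(\gamma),\qquad
\Psi(x,y)=\Gamma_y\sum_{d}z^d\,S(x-d,y).
\end{equation}
The product runs over the positive affine roots $\gamma=\alpha+n\delta$
such that $\pr{y\lambda}{\alpha^\vee}<0$ for ample $\lambda$. Thus
$\Psi(x,y)$ is a formal Laurent series in $z$ whose coefficients are
meromorphic functions of $a\in T$. By \eqref{eq:shift},
\begin{equation}\label{eq:quasi}
\Psi(x+\gamma,y)=z^\gamma\Psi(x,y)=\Psi(x,y-\gamma).
\end{equation}
On vectors with $\phi_{x+\gamma}=z^\gamma\phi_x$, each $R_i(\xi)$ acts as
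a square matrix of size $|W/W_P|$. Only $R_0$ depends on $z$. Write
$\Psi_y$ for the column $\Psi(\cdot,y)$.

\begin{thm}\label{thm:local}
$\mathrm{(i)}$ For $0\le i\le r$, we have $s_i\Psi_y=R_i\Psi_{s_iy}$. In
particular, with the notation \eqref{eq:word}, the qKZ equations
\begin{equation}\label{eq:qKZ}
z^{w^{-1}\nu}\,\Psi_w(q^\nu a)
=R_{i_l}(e^{\gamma_l})\cdots R_{i_1}(e^{\gamma_1})\,\Psi_w(a)
\end{equation}
hold for all $\nu\in Q^\vee$ and $w\in W/W_P$.

$\mathrm{(ii)}$ The matrix $(\Psi(v,w))_{v,w\in W/W_P}$ is an invertible
power series in $z$, and
\[
\Psi(v,w)|_{z=0}=\mC(C_v\subset X)|_w\,
\prod_\xi\frac{(tq\xi;q)_\infty}{(\xi;q)_\infty},
\]
where $\xi$ runs over the characters of $T^*_wX$.
\end{thm}

For $X=G/B$, let $Z_d^\circ=\{f\in M_d:f(\infty)=e\}$ be the space of based
maps, and put
\[
V=\prod_{\alpha>0}\frac{(te^{-\alpha};q)_\infty}{(e^{-\alpha};q)_\infty}
\sum_dz^d\loc_{(e,d)}Z_d^\circ .
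\]

\begin{corollary}\label{cor:HC}
Let $f=\sum_\nu f_\nu Y^\nu$ be $W$-invariant, and let
$D_f=\sum_\nu A_\nu\tau_\nu$ be its Macdonald operator. Then
\[
\sum_\nu A_\nu z^{-\nu}\tau_\nu V
=\Bigl(\sum_\nu f_\nu\,t^{-\pr\rho\nu}z^{-\nu}\Bigr)V .
\]
\end{corollary}

\subsubsection{Intersection cohomology characters}

Let $X=G/B$. The closure $QM_d$ of $M_d$ in $\cP_d$ is Drinfeld's space of
quasimaps. Let $\IC_d$ be its intersection cohomology Hodge module,
shifted so as to restrict to the constant sheaf on $M_d$. Put
\[
I\Omega^p_d=\operatorname{gr}^F_{-p}\operatorname{DR}(\IC_d)[p],\qquad
H_d(\lambda)=\sum_p(-t)^p\chi\bigl(QM_d,I\Omega_d^p\otimes\cO(\lambda)\bigr).
\]
For $G=SL_N$, the complex $I\Omega^p_d$ is the direct image of $\Omega^p$
from the Laumon resolution, so $H_d(\lambda)$ is the character studied in
\cite{BFS}. Below, $\eta$ runs over the positive coroots and
$|\eta|=\pr\rho\eta$.

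\begin{thm}\label{thm:IC}
Let $\lambda\in\Lambda$, and let $d$ vary so that $\pr{\alpha_i}d\to\infty$
for $1\le i\le r$. Then every coefficient of $H_d(\lambda)$ stabilizes.
The limit is zero if $\lambda$ is not dominant. For dominant $\lambda$,
\begin{equation}\label{eq:BFS}
\lim_dH_d(\lambda)=H_\infty\prod_\eta
\frac{(t^{|\eta|};q)_{\pr\lambda\eta}}{(qt^{|\eta|-1};q)_{\pr\lambda\eta}}
\;P_\lambda,
\end{equation}
where
$H_\infty=\prod_\eta(1-t^{|\eta|})^{-1}\prod_{|\eta|>1}(1-t^{|\eta|-1})^{-1}$.
\end{thm}

\subsection{Exchange relation}

Let $G_i\subset G[u^{\pm1}]$ be the copy of $SL_2$ with roots
$\pm\alpha_i$. It acts locally finitely on each $V_j[u^{\pm1}]$. Its Weyl
element acts on the $\bT$-equivariant $K$-theory of $\cP$, extending the
action of $s_i$ on characters. We denote this action by $s_i$ as well.

\begin{prop}\label{prop:exchange}
For $0\le i\le r$, we have
\begin{equation}\label{eq:exchange}
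(s_i\sM)\,\widetilde R_i=R_i\,\sM .
\end{equation}
\end{prop}

\begin{proof}
We treat one block at a time. Fix $x$ and $y$ that are not $i$-negative,
and let $Y$ be the union of the sets $M(x',y')$ with $x'\in\{x,s_ix\}$ and
$y'\in\{y,s_iy\}$. Put $F=G_ix$ and $F'=G_iy$. If $x$ is $i$-neutral,
then $F$ is a point. Otherwise $F\cong\PP^1$, with cotangent characters
$e^{-\alpha_i}$ at $x$ and $e^{\alpha_i}$ at $s_ix$. The same applies to $F'$.

We first construct an equivariant map $Y\to F\times F'$. The union of all
the sets $M(\cdot,\cdot)$ consists of the tuples in $\cP$ whose value at
every $u\in\C^\times$ is a point of $X$. It is therefore stable under
$G[u^{\pm1}]$. Let $I=\{g\in G[[u]]:g(0)\in B\}$. The tuples of nonzero
vectors that represent points of $X$ form a $G$-orbit, so arcs in this
orbit lift to $G[[u]]$. Hence a point has first index $x'$ exactly when
its expansion at $u=0$ lies in $Ix'$.

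Choose a cocharacter $\sigma$ of $\bT$ that vanishes on $\alpha_i$ and is
positive on the other affine simple roots. The parahoric subgroup
generated by $I$ and $G_i$ is $U_iG_iT$, where the Lie algebra of the
radical $U_i$ has negative $\sigma$-weights. Its orbit through $x$ is
$Ix\cup Is_ix$. On this orbit, projection to the components of highest
$\sigma$-weight is a $G_i\bT$-equivariant map $p_0$ to $F$, and
$p_0^{-1}(x)=Ix$. Using $B^+$ and the expansion at $u=\infty$, we obtain
in the same way a map $p_\infty$ to $F'$. The second index is $s_iy$
exactly when $p_\infty=s_iy$. Thus $Y$ is $G_i\bT$-stable, and
$(p_0,p_\infty)$ is the required map.

Let $\kappa=\mC(Y\to\cP\times F\times F')$. For fixed points $m\in F$ and
$n\in F'$, put
\[
K(m,n)=\frac{\kappa|_{\cP\times(m,n)}}
{\lambda_{-t}(T_m^*F)\,\lambda_{-t}(T^*_nF')} .
\]
Equivariance gives $s_iK(m,n)=K(s_im,s_in)$.

Let $F_0$ be $F$ or $\{x\}$, let $F_0'$ be $F'$ or $\{s_iy\}$, and let
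$Y_0$ be the preimage of $F_0\times F_0'$ in $Y$. The subvariety
$F_0\times F_0'$ is transversal to the $G_i$-orbits. Indeed, $G_i$ is
transitive on each factor, and if both factors are lines, then $(x,s_iy)$
lies in the open orbit. The action map
\[
G_i\times\cP\times F_0\times F_0'\longrightarrow\cP\times F\times F'
\]
is therefore smooth. It is $\bT$-equivariant for the conjugation action on
$G_i$, and it pulls $Y$ back to $G_i\times Y_0$. Apply the smooth pullback
formula of Theorem~\ref{thm:mC} and restrict to $1\in G_i$. This gives
\[
\mC(Y_0\to\cP\times F_0\times F_0')
=\kappa|_{\cP\times F_0\times F_0'}\big/\lambda_{-t}(N^*),
\]
where $N$ is the normal bundle of $F_0\times F_0'$. We push forward to
$\cP$ by localization and obtain
\begin{equation}\label{eq:Y0}
\mC(Y_0)=\sum_{(m,n)\in(F_0\times F'_0)^{\bT}}
\frac{\lambda_{-t}(T_m^*F_0\oplus T_n^*F_0')}
{\lambda_{-1}(T_m^*F_0\oplus T_n^*F_0')}\,K(m,n).
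\end{equation}

Write $c_\pm=c(\pm\alpha_i)$. By \eqref{eq:Y0} and additivity, our block
of $\sM$ equals $AKA'$, where
\[
A=\begin{pmatrix}1&0\\ c_--1&c_+\end{pmatrix},\qquad
A'=\begin{pmatrix}c_-&0\\ c_+-1&1\end{pmatrix}.
\]
Also $s_iK=\Pi K\Pi$ with
$\Pi=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For a
neutral index, the matrices on the corresponding side are replaced by $1$.
Since
\[
R(e^{\alpha_i})=\frac1{c_+}\begin{pmatrix}1-c_-&1\\ t&c_+-1\end{pmatrix},\qquad
\widetilde R(e^{\alpha_i})=\frac1{c_+}\begin{pmatrix}c_+-1&1\\ t&1-c_-\end{pmatrix}
\]
and $(c_+-1)(c_--1)+t=c_+c_-$, we have $(s_iA)\Pi=RA$ and
$\Pi(s_iA')\widetilde R=A'$. These two identities give
\eqref{eq:exchange}.
\end{proof}

The bundle $\cO(\lambda)$ is $G_i\bT$-equivariant, so we also have
\begin{equation}\label{eq:exchangeE}
(s_i\sE)\,\widetilde R_i=R_i\,\sE .
\end{equation}

\subsection{Relation with the six-vertex model of types $B$ and $C$}

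Let $X=LG(N,2N)$. As in \cite{Mo}, take the simple roots $2\varepsilon_1$
and $\varepsilon_{j+1}-\varepsilon_j$, and put $w_j=e^{\varepsilon_j}$.
Encode the weight $\sum\pm\varepsilon_j$ of a fixed point by a binary word,
with $1$ for each minus sign. Then $\Psi_w$ takes values in
$(\C^2)^{\otimes N}$, and the matrices $R_i$ act as follows.
\begin{itemize}
\item The root $\varepsilon_{j+1}-\varepsilon_j$ acts on sites $j,j+1$. It
acts by $1$ on the states $00$ and $11$, and by $R(w_{j+1}/w_j)$ on
$(10,01)$.
\item The root $2\varepsilon_1$ acts by $R(w_1^2)$ on the states $(0,1)$ of
the first site.
\item The root $\alpha_0$ acts by $R(qw_N^{-2})$ on the components
$(\phi_{\cdots1},z^{-1}\phi_{\cdots0})$.
\end{itemize}
For $OG(N,2N+1)$, replace $w_1^2$ by $w_1$, and let $\alpha_0$ act by
$R(qw_{N-1}^{-1}w_N^{-1})$ on $(\phi_{\cdots11},z^{-1}\phi_{\cdots00})$ and
by $1$ on the other components.

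Up to a common factor, the bulk weights are those of \cite{Mo}, whose
parameter $q$ is our $t$. The triangular matrices $K^C(u)$ and $K^B(u)$ of
\cite{Mo} are the values at $t=0$ of $R(u^{-2})$ and $R(u^{-1})$. Thus the
geometry requires the same $t$ at the boundary as in the bulk.

For $LG(N,2N)$, equation \eqref{eq:qKZ} is a boundary qKZ equation with two
non-triangular $K$-matrices. Such equations were studied through Hecke
algebras in \cite{SV}. Theorem~\ref{thm:local} realizes a basis of $2^N$
solutions geometrically. Theorem~\ref{thm:global} does the same for a
Laurent polynomial solution at each $z=q^k$, $k\ge1$.

\section{Algebraic properties of the characters}

\subsection{Newton polytopes and convergence}

In this subsection, $\lambda\in\Lambda_P$ is dominant but need not be ample.

\begin{lem}\label{lem:Newton}
Let $Y\subset M_d$ be $\bT$-stable and constructible. Then
$\chi_t(Y,\lambda)$ is a $\Z[t]$-linear combination of monomials
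$q^ne^\mu$ with $n\ge0$ and $\mu\in\Conv(W\lambda)$. If $\pr\lambda d>0$,
no monomial has $\mu=\lambda$.
\end{lem}

\begin{proof}
By additivity, we may assume that $Y$ is smooth and use \eqref{eq:log}.
Let $\sigma$ be a cocharacter of $\bT$. Localize to $\overline Y{}^\sigma$,
translate the argument of the character by $\sigma(s)$, and let
$s\to\infty$. In the contribution of a fixed component $K$, a Chern root
$\xi$ of the conormal bundle gives the factor
\[
\frac{(1-t)\xi}{1-\xi}\qquad\text{or}\qquad\frac{1-t\xi}{1-\xi}.
\]
The first form occurs for the conormal lines of the components of $D$ that
contain $K$, and the second for the remaining roots. Both stay bounded.
Hence the $\sigma$-degree of $\chi_t(Y,\lambda)$ is at most the largest
$\sigma$-weight of $\cO(\lambda)$ on $\cP_d^\sigma$. The weights of
$\cO(\lambda)$ on $\cP_d^\bT$ lie in
$\Conv(W\lambda)+\mathbb R_{\ge0}\delta$. Since $\sigma$ is arbitrary, the
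first assertion follows.

Now take $\sigma=2\rho^\vee$. Let $\Sigma\subset\cP_d$ be the locus where,
for each $j$ with $\lambda_j>0$, the $j$-th component is a scalar
polynomial times the lowest weight vector. A component $K$ can contribute
in degree $\pr\lambda\sigma$ only if it maps into $\Sigma$.

The limit as $s\to\infty$ selects the highest $\sigma$-weight. So a point
whose limit lies in $\Sigma$ lies in $\Sigma$ itself. If $\pr\lambda d>0$,
then $M_d\cap\Sigma=\emptyset$. The Bia\l ynicki-Birula cell of points
tending to $K$ is then contained in a component of $D$. Its tangent space
along $K$ is the sum of the nonpositive weight spaces, so the conormal
line $\xi$ of that component has negative weight. The factor
$(1-t)\xi/(1-\xi)$ tends to zero, which proves the second assertion.
\end{proof}

\begin{lem}\label{lem:convergence}
There is a constant $C\ge1$ such that $\sE(v,(w,d))$ is divisible by $q^N$
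whenever $\pr\lambda d\ge CN$.
\end{lem}

\begin{proof}
Define an operator on row vectors $f=(f_y)_{y\in\cW}$ by
\[
\sT_if=c(\alpha_i)(s_if)\widetilde R_i+(c(-\alpha_i)-1)f .
\]
At an $i$-neutral index, it acts as $\cT_i$. If $y$ is $i$-positive,
$y'=s_iy$ and $\xi=e^{\alpha_i}$, then
\begin{align*}
(\sT_if)_y&=t\,s_if_{y'}+(1-t)\frac{\xi\, s_if_y-f_y}{1-\xi},\\
(\sT_if)_{y'}&=s_if_y+(1-t)\frac{s_if_{y'}-f_{y'}}{1-\xi}.
\end{align*}
Thus $\sT_i$ replaces a monomial of affine weight $\mu$ by monomials with
weights on the segment $[\mu,s_i\mu]$.

By \eqref{eq:exchangeE}, the rows $\sE_x$ satisfy \eqref{eq:Hecke} with
$\sT_i$ in place of $\cT_i$. Fix a regular dominant $\nu\in Q^\vee$.
Following the chain \eqref{eq:chain} and using \eqref{eq:shift}, we get
\begin{equation}\label{eq:recursion}
t^m\,\sE(e,y)=q^{\pr\lambda\nu}
\bigl(\sT_{i_l}\cdots\sT_{i_1}\sE_e\bigr)_{y-\nu},
\end{equation}
where $m$ is the number of neutral steps.

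We claim that, for $\mu\in\Conv(W\lambda)$, the operator
$q^{\pr\lambda\nu}\sT_{i_l}\cdots\sT_{i_1}$ replaces $e^\mu$ by monomials
$q^ne^{\mu'}$ such that
\begin{equation}\label{eq:gain}
n\ge0,\qquad\text{and}\qquad n>0\ \text{ unless }\ \mu'=\lambda .
\end{equation}
Regard $\mu+n\delta$ as the affine function $h\mapsto\pr\mu h+n$ on
$Q^\vee\otimes\mathbb R$, where $\tau_\nu$ acts by $h\mapsto h+\nu$. Take
$h=\epsilon\rho^\vee$ with $\epsilon>0$ small, so that $h$ lies in the
fundamental alcove and $\nu-h$ is dominant.

Suppose that an affine root hyperplane separates a point $h'$ from the
fundamental alcove. The reflection of $h'$ in it lies between $h'$ and the
reflection of $h'$ in the parallel hyperplane through $0$. Applying this
along a chain in the Bruhat order gives $g^{-1}h\in\Conv W(h-\nu)$ for all
$g\le\tau_\nu$. Consequently,
\[
(g\mu)(h)=\pr\mu{g^{-1}h}\ge\pr\lambda{h-\nu}.
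\]
The weights produced from $\mu$ by $\sT_{i_l}\cdots\sT_{i_1}$ lie in the
convex hull of these $g\mu$. Therefore $\mu'\in\Conv(W\lambda)$ and
$n\ge\epsilon\pr{\lambda-\mu'}{\rho^\vee}$. This proves \eqref{eq:gain}.

The right side of \eqref{eq:recursion} involves only the entries
$\sE(e,g^{-1}(y-\nu))$ with $g\le\tau_\nu$. Since $W/W_P$ is finite, there
is a constant $C\ge1$ such that their degrees $d'$ and the degree $d$ of
$y$ always satisfy $|\pr\lambda{d-d'}|\le C$.

We now prove the lemma for $v=e$ by induction on $N$. The case $N=0$ is
Lemma~\ref{lem:Newton}. Let $\pr\lambda d\ge C(N+1)$. All entries used on
the right of \eqref{eq:recursion} are divisible by $q^N$. By
\eqref{eq:gain}, so is $\sE(e,y)$, and its coefficient of $q^N$ is a
multiple of $e^\lambda$. That coefficient vanishes by the second part of
Lemma~\ref{lem:Newton}, which completes the induction.

Finally, $\sE_v$ is obtained from $\sE_e$ by operators $\sT_i$ with
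$i\ne0$. These change neither $d$ nor the exponent of $q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}

\begin{proof}
Since $\lambda$ is ample, only finitely many effective degrees satisfy a
given bound on $\pr\lambda d$. By Lemmas~\ref{lem:Newton} and
\ref{lem:convergence}, the sums
\[
F_x=\sum_y\sE(x,y)
\]
converge $q$-adically and involve only finitely many $e^\mu$. They belong
to the group algebra of $\Lambda$ over $\mathbb Q(t)((q))$. The left side
of \eqref{eq:E} is $F_v$.

Sum \eqref{eq:exchangeE} over all columns. The rows of $\widetilde R_i$ sum
to $1$, so $s_iF=R_iF$. For dominant $\nu\in Q^\vee$, equations
\eqref{eq:Hecke}, \eqref{eq:chain} and \eqref{eq:shift} give
\[
\cT_{\tau_\nu}F_e=t^mF_{e-\nu}=t^mq^{-\pr\lambda\nu}F_e .
\]
By Theorem~\ref{thm:Mac}, $F_e$ is a scalar multiple of $E_\lambda$. The
constant map contributes $e^\lambda$ to $F_e$. By Lemma~\ref{lem:Newton},
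no other degree contributes to this weight. Hence $F_e=E_\lambda$, and
\eqref{eq:Hecke} gives $F_v=\cT_vE_\lambda$.

For each simple reflection $s_i\in W_P$, we have $\cT_iF_e=tF_e$. Therefore
$\sum_vF_v$ is proportional to $\sum_{w\in W}\cT_wE_\lambda$, and hence to
$P_\lambda$. Again only $d=0$ contributes to the coefficient of
$e^\lambda$. In the localization formula for $\chi_t(X,\lambda)$, the point
$e$ gives $e^\lambda$ times factors $c(-\alpha)$ with $\alpha>0$. The other
points give terms of smaller $\rho^\vee$-degree. So the coefficient is $1$,
and \eqref{eq:P} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local} and Corollary~\ref{cor:HC}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $y$ be $i$-positive and $y'=s_iy$. The expansion at $\infty$ of a point
of $M(x,y')$ lies in the opposite Iwahori orbit of $y'$. Hence the weights
of its $j$-th component lie in $-y'\omega_j+\sum_{k=0}^r\Z_{\ge0}\alpha_k$.
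For some $j$, this set does not contain $-y\omega_j$. Thus $y$ is not in
the closure of $M(x,y')$, and $\loc_yM(x,y')=0$.

Take column $y'$ of \eqref{eq:exchange} and localize at $y'$. The $(y,y')$
entry of $\widetilde R_i$ is $c(\alpha_i)^{-1}$, so
\[
c(\alpha_i)^{-1}s_iS(\cdot,y)=R_iS(\cdot,y').
\]
Since $s_i$ permutes the positive affine roots other than $\alpha_i$, we
have $\Gamma_{y'}=c(\alpha_i)s_i\Gamma_y$. This proves
$s_i\Psi_y=R_i\Psi_{s_iy}$ for $i$-positive $y$. The $i$-negative case
follows from $R(\xi)R(\xi^{-1})=1$. If $y$ is $i$-neutral, localize column
$y$ at $y$ and use $s_i\Gamma_y=\Gamma_y$.

Iterating along \eqref{eq:word}, we obtain
\[
\tau_\nu^{-1}\Psi_{\tau_\nu w}
=R_{i_l}(e^{\gamma_l})\cdots R_{i_1}(e^{\gamma_1})\Psi_w .
\]
Now $\tau_\nu w=w-w^{-1}\nu$ in $\cW$, and $\tau_\nu^{-1}$ substitutes
$q^\nu a$ for $a$. Thus \eqref{eq:quasi} gives \eqref{eq:qKZ}.

For (ii), only effective degrees occur in $\Psi(v,w)$, and the constant
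term is $\Gamma_w\loc_w(C_v\cap C^w)$. The standard chart of $X$ at $w$ is
equivariantly isomorphic to $C_w\times C^w$, and $C_v$ corresponds to
$C_w\times(C_v\cap C^w)$. The factors of $\Gamma_w$ with $n=0$ multiply to
$\loc_wC_w$. This gives the stated formula. The resulting matrix is
triangular with nonzero diagonal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HC}]
We use the symmetrization argument of the Cherednik--Matsuo correspondence;
see \cite{St}. Regard $\phi_x=\Psi(x,\cdot)$ as a function on $\cW$, and
let $W_\af$ act on such functions by $(g\phi)(y)=g(\phi(g^{-1}y))$.
Theorem~\ref{thm:local}\,(i) then gives \eqref{eq:Hecke}. By
\eqref{eq:chain} and \eqref{eq:quasi},
\[
Y^\nu\phi_e=t^{-\pr\rho\nu}z^{-\nu}\phi_e .
\]
The function $\phi=\sum_{v\in W}\phi_v=\sum_v\cT_v\phi_e$ is $W$-invariant.
Since $f$ is central, $D_f\phi=f\phi$ is $\phi$ times the stated
eigenvalue. We evaluate this identity at $y=e$, using
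$(\tau_\nu\phi)(e)=z^{-\nu}\tau_\nu(\phi(e))$.

It remains to see that $\phi(e)=V$. The unipotent radical of $B^+$ acts
simply transitively on $C^e$. It identifies the maps with
$f(\infty)\in C^e$ with $C^e\times Z_d^\circ$, and does the same for their
closures near $(e,d)$. Finally, $\Gamma_e\loc_eC^e$ is the prefactor of $V$.
\end{proof}

\section{Further properties: intersection cohomology}

Throughout this section, $X=G/B$. For a variety $F$, write $\chi_t(F)$ for
its compactly supported $\chi_y$-genus at $y=-t$, so that $\chi_t(\C)=t$.

\subsection{Generating function}

We use the stalk formula \eqref{eq:stalk}. The map occurring in it extends
to $\cP_{d-b}\times\prod_\eta\PP^{n_\eta}$, and it pulls $\cO(\lambda)$
back to the external product of $\cO(\lambda)$ and the bundles
$\cO(\pr\lambda\eta)$. Therefore
\begin{equation}\label{eq:generating}
\sum_dz^dH_d(\lambda)=\sum_dz^d\chi_t(M_d,\lambda)\cdot
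\prod_\eta\zeta_{\pr\lambda\eta}\bigl(t^{|\eta|-1}z^\eta\bigr),
\end{equation}
where $\zeta_l(x)=\sum_nx^n\chi_t(\PP^n,\cO(l))$ and
$\PP^n=\PP(\C[u]_{\le n})$. For $l\ge0$, localization at the points $u^j$
and the $q$-binomial theorem give
\begin{equation}\label{eq:zeta}
\zeta_l(x)=\sum_{j,k\ge0}\frac{(q/t;q)_j}{(q;q)_j}(tq^lx)^j\,
\frac{(tq;q)_k}{(q;q)_k}x^k
=\frac{(tx;q)_l}{(1-x)(1-tx)(qx;q)_l}.
\end{equation}

\subsection{Dominant weights}

To treat weights that are not regular, we need a special value of the
Eisenstein series of $\PP^1$. We use the classical Hecke modification
argument.

\begin{lem}\label{lem:Eis}
Let $L$ be a connected reductive group and $\mathcal E$ an $L$-bundle on
$\PP^1$. Let $\mathrm{Red}_k(\mathcal E)$ be the variety of its Borel
reductions of degree $k$. Then $\chi_t(\mathrm{Red}_k(\mathcal E))$ tends
to zero $t$-adically as $k\to\infty$, and
\[
\sum_k\chi_t(\mathrm{Red}_k(\mathcal E))=1 .
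\]
\end{lem}

\begin{proof}
First let $\mathcal E=\mathcal E_0$ be trivial. The statement is
multiplicative over the simple factors, so we may take $L=G$. Let
$Z_d\subset QM_d$ consist of the quasimaps that are defined at $\infty$ and
take the value $e$ there. It has dimension $2\pr\rho d$. By
$G$-equivariance, $\IC_d$ restricts to its intersection complex.

Loop rotation contracts $Z_d$ to the point $(e,d)$. Its compactly supported
intersection cohomology is therefore Poincar\'e dual to the stalk at this
point. We compute $\chi_t$ in this way and also stratum by stratum, using
\eqref{eq:stalk} both times. The result is the Gindikin--Karpelevich formula
\[
\prod_\eta\frac1{1-t^{|\eta|+1}z^\eta}
=\sum_dz^d\chi_t(Z_d^\circ)\prod_\eta\frac1{1-t^{|\eta|}z^\eta}.
\]
Since $\chi_t(M_d)=\chi_t(G/B)\chi_t(Z^\circ_d)$ and
$\chi_t(G/B)=\prod_\eta(1-t^{|\eta|+1})/(1-t^{|\eta|})$, the assertion for
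$\mathcal E_0$ follows.

In general, $\mathcal E\cong\mathcal E_\nu$ for a dominant cocharacter
$\nu$. Let $\mathrm{Gr}^\nu$ be the variety of modifications of
$\mathcal E_0$ at $0$ of type $\nu$. Let $A_{\nu'}\subset\mathrm{Gr}^\nu$
be the locus where the modified bundle is isomorphic to
$\mathcal E_{\nu'}$. Only $\nu'\le\nu$ occur, and $A_\nu$ is a flag variety
of $L$.

Borel reductions extend uniquely across $0$. Hence those of $\mathcal E_0$
and those of a modification correspond bijectively. For a given reduction
of $\mathcal E_0$, the change of degree $\gamma$ divides $\mathrm{Gr}^\nu$
into finitely many pieces $B_\gamma$, its intersections with the
semi-infinite orbits. Up to isomorphism, they do not depend on the reduction.

Project the variety of pairs (modification, reduction of degree $k$) in the
two ways. On each stratum we get a fibre bundle whose structure group is
$\operatorname{Aut}(\mathcal E_{\nu'})$ or a group of jets of the Borel
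subgroup. These groups are connected, so \eqref{eq:fibration} gives
\[
\sum_{\nu'\le\nu}\chi_t(A_{\nu'})\,\chi_t(\mathrm{Red}_k(\mathcal E_{\nu'}))
=\sum_\gamma\chi_t(B_\gamma)\,\chi_t(\mathrm{Red}_{k-\gamma}(\mathcal E_0)).
\]
We have $\sum\chi_t(A_{\nu'})=\sum\chi_t(B_\gamma)$, and $\chi_t(A_\nu)$ is
a unit in $\Z[[t]]$. Summing over $k$ proves the lemma by induction on $\nu$.
\end{proof}

Call a family in $\Z[\Lambda][[q,t]]$ \emph{summable} if each $q^nt^p$
occurs in only finitely many of its members.

\begin{prop}\label{prop:GB}
For $X=G/B$ and every dominant $\lambda$, the family $\chi_t(M_d,\lambda)$
is summable, and its sum is $P_\lambda$.
\end{prop}

\begin{proof}
Let $\lambda$ be ample on $G/P$, and let $L$ be the Levi quotient of $P$.
Fix a degree $\bar d$ for $G/P$. A map in $M_{\bar d}(G/P)$ induces an
$L$-bundle $\mathcal E$ on $\PP^1$, and its lifts to $G/B$ are the Borel
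reductions of $\mathcal E$.

The isomorphism type of $\mathcal E$ divides $M_{\bar d}(G/P)$ into finitely
many $\bT$-stable strata. Over each of them, $M_d$ is a fibre bundle with
structure group $\operatorname{Aut}(\mathcal E)$. The bundle $\cO(\lambda)$
is pulled back from $\cP_{\bar d}$. Thus \eqref{eq:fibration} and
Lemma~\ref{lem:Eis} give the $t$-adically convergent identity
\[
\sum_{d\mapsto\bar d}\chi_t(M_d,\lambda)=\chi_t(M_{\bar d}(G/P),\lambda).
\]
By Lemma~\ref{lem:convergence} applied to $G/B$, only finitely many
$\bar d$ contribute to a given power of $q$. The claim now follows from
Theorem~\ref{thm:global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IC} for dominant $\lambda$]
Multiply \eqref{eq:generating} by $\prod_{i=1}^r(1-z_i)$, and write the
result as $\sum_dh_dz^d$. By \eqref{eq:zeta}, every remaining denominator
has the form $1-q^nt^pz^\eta$ with $n,p\ge0$ and $n+p>0$. Together with
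Proposition~\ref{prop:GB}, this shows that $(h_d)$ is summable. Its sum is
obtained by setting $z=1$, and equals the right side of \eqref{eq:BFS}.
Finally, $H_d(\lambda)=\sum_{d'\le d}h_{d'}$, and all coordinates $d_i$
tend to infinity.
\end{proof}

\subsection{Non-dominant weights}

\begin{proof}[Proof of Theorem~\ref{thm:IC} for non-dominant $\lambda$]
Choose $i$ with $l=\pr\lambda{\alpha_i^\vee}<0$. Let $N_{d'}\subset QM_{d'}$
consist of the quasimaps whose components other than the $i$-th have no
zeros on $\PP^1$. It is the disjoint union of the strata
$M_{d'-n\alpha_i^\vee}\times\PP^n$.

Let $P_i$ be the minimal parabolic subgroup of $\alpha_i$. Then
$G/B=\PP(\mathcal F)$ for a rank two subbundle
$\mathcal F\subset V_i\otimes\cO$ on $G/P_i$. The fibre of $N_{d'}$ over a
map $f:\PP^1\to G/P_i$ is
\[
\PP H^0\bigl(\PP^1,f^*\mathcal F\otimes\cO(d'_i)\bigr),
\]
linearly embedded in the $i$-th factor of $\cP_{d'}$. By Riemann--Roch, its
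dimension $k$ is at least $\pr{\alpha_i}{d'}+1$.

Stratify the base by $k$. Over each stratum, $N_{d'}$ is the pullback of
the universal $\PP^k$-bundle on a Grassmannian. Moreover, $\cO(\lambda)$ is
the relative $\cO(l)$ times a line bundle from the other factors of
$\cP_{d'}$. By Bott's formula, $\Omega^j_{\PP^k}(l)$ is acyclic for
$j\le k+l$. The smooth pullback formula therefore shows that
$\chi_t(N_{d'},\lambda)$ has $t$-adic order at least
\begin{equation}\label{eq:order}
\pr{\alpha_i}{d'}+l+2 .
\end{equation}

In \eqref{eq:stalk}, fix $n_\eta$ for $\eta\ne\alpha_i^\vee$ and sum over
$n_{\alpha_i^\vee}$. The contribution to $H_d(\lambda)$ is a multiple of
\[
t^{\sum n_\eta(|\eta|-1)}\chi_t(N_{d'},\lambda),\qquad
d'=d-\sum_{\eta\ne\alpha_i^\vee}n_\eta\eta .
\]
It can contain $t^p$ only if $\sum_{|\eta|>1}n_\eta\le p$. We always have
$\pr{\alpha_i}\eta\le3$, and $\pr{\alpha_i}\eta\le0$ for simple
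$\eta\ne\alpha_i^\vee$. Hence $\pr{\alpha_i}{d'}\ge\pr{\alpha_i}d-3p$. By
\eqref{eq:order}, the coefficient of $t^p$ in $H_d(\lambda)$ vanishes once
$\pr{\alpha_i}d>4p-l-2$.
\end{proof}

\section{Discussion}

In type $A$, solutions of the qKZ equations are obtained by integrating
weight functions over quasimap spaces. For a general group, the same role
is played by the motivic Chern classes of the spaces $M(x,y)$. Their local
contributions give a basis of series solutions, and their global characters
give the Macdonald polynomials.

Three questions are not addressed here. The conjecture in \cite{BFS} is
phrased on an infinite-dimensional scheme of formal arcs. We construct no
sheaves on that scheme: Theorem~\ref{thm:IC} is a limit over
finite-dimensional spaces, like the theorem proved there for $SL_N$.
Next, all roots carry the same parameter $t$, so general Koornwinder
polynomials are not covered. Finally, we do not give a contour integral
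for $\Psi$ outside type $A$.

\appendix
\section{Motivic Chern classes, Macdonald polynomials and stalks}

\begin{thm}[{\cite{BSY}, \cite[Theorem~4.2]{AMSS}, \cite{FRW}}]\label{thm:mC}
Let $Z$ be a smooth quasi-projective $\bT$-variety. To each equivariant map
$Y\to Z$ one can attach a class $\mC(Y\to Z)\in K^\bT(Z)[t]$ that is
additive in $Y$, commutes with proper pushforward and external products,
and satisfies $\mC(\mathrm{id}_Z)=\lambda_{-t}(T^*Z)$. For a smooth
equivariant map $\pi:Z'\to Z$,
\[
\mC(Y\times_ZZ'\to Z')=\lambda_{-t}(T^*_\pi)\,\pi^*\mC(Y\to Z).
\]
\end{thm}

Here $\lambda_{-t}(E)=\sum_p(-t)^p\bigwedge^pE$. Formula \eqref{eq:log}
follows by inclusion--exclusion over the components of $D$.

The class $\mC(f:Y\to Z)$ is obtained by applying
$\sum_p(-t)^p\operatorname{gr}^F_{-p}\operatorname{DR}(\cdot)[p]$ to the
complex of mixed Hodge modules $f_!\mathbb Q_Y$ \cite{BSY}; see \cite{Ta}
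for the equivariant setting. Since $\bT$ is connected, the composition
factors of an equivariant Hodge module are equivariant in a unique way.
Identities between classes of equivariant Hodge modules can therefore be
checked without the group action.

In particular, let an equivariant map $Y\to Y'$ over $Z$ be a fibre bundle
with fibre $F$ and connected structure group. Its direct images have
trivial monodromy, so they are constant variations of mixed Hodge
structure. Hence
\begin{equation}\label{eq:fibration}
\mC(Y\to Z)=\chi_t(F)\,\mC(Y'\to Z).
\end{equation}

The operators \eqref{eq:DL} are $t^{1/2}$ times the Demazure--Lusztig
operators of \cite{Mac} for the affine roots $\alpha+n\delta$ with equal
parameters. They satisfy the braid relations, so $\cT_g$ is defined for
$g\in W_\af$. The polynomials $P_\lambda$ are orthogonal for the weight
$\prod_\alpha(e^\alpha;q)_\infty/(te^\alpha;q)_\infty$, where $\alpha$ runs
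over all roots.

\begin{thm}[{\cite[Chapters~4 and 5]{Mac}}]\label{thm:Mac}
The operators $Y^\nu=t^{-\pr\rho\nu}\cT_{\tau_\nu}$, for dominant $\nu$,
extend to an action of $Q^\vee$.

$\mathrm{(i)}$ The polynomials $E_\mu$, $\mu\in\Lambda$, form a joint
eigenbasis of $\mathbb Q(q,t)[\Lambda]$. The coefficient of $e^\mu$ in
$E_\mu$ is $1$. The eigenvalue of $Y^\nu$ on $E_\mu$ is $q^{-\pr\mu\nu}$
times a power of $t$.

$\mathrm{(ii)}$ For dominant $\lambda$, the sum $\sum_{w\in W}\cT_wE_\lambda$
is a scalar multiple of $P_\lambda$.

$\mathrm{(iii)}$ A $W$-invariant combination $f$ of the $Y^\nu$ commutes with
all $\cT_i$. On $W$-invariant functions it acts as a difference operator
$D_f$, the Macdonald operator.
\end{thm}

For $X=G/B$, the space $QM_d$ is stratified by the products
$M_{d-b}\times\prod_j\PP^{b_j}$, where the second factor records the common
zeros of each component. Given $b=\sum_\eta n_\eta\eta$, define a map
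$M_{d-b}\times\prod_\eta\PP^{n_\eta}\to QM_d$ by multiplying the $j$-th
component by $\prod_\eta g_\eta^{\pr{\omega_j}\eta}$, where
$g_\eta\in\C[u]_{\le n_\eta}$. It is finite over the stratum of $b$.

\begin{thm}[{\cite{FFKM}, \cite[Theorem~1.12]{BFGM}}]
On the stratum of $b$, the odd cohomology sheaves of $\IC_d$ vanish. The
sheaf in degree $2k$ has Hodge type $(k,k)$. It is the sum of the direct
images of the constant sheaves under the above maps, over all
decompositions $b=\sum n_\eta\eta$ with $\sum n_\eta(|\eta|-1)=k$.
\end{thm}

Write $\mathbb L$ for the class of the Tate structure $\mathbb Q(-1)$,
which $\mC$ sends to $t$. In the Grothendieck group of mixed Hodge modules,
the theorem gives
\begin{equation}\label{eq:stalk}
[\IC_d]=\sum_{(n_\eta)}\mathbb L^{\sum n_\eta(|\eta|-1)}
\Bigl[M_{d-b}\times\prod_\eta\PP^{n_\eta}\to QM_d\Bigr],
\qquad b=\sum_\eta n_\eta\eta .
\end{equation}

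\begin{thebibliography}{99}

\bibitem{AO} M.~Aganagic and A.~Okounkov,
Quasimap counts and Bethe eigenfunctions,
Mosc. Math. J. 17 (2017).

\bibitem{AMSS} P.~Aluffi, L.~C.~Mihalcea, J.~Sch\"urmann and C.~Su,
Motivic Chern classes of Schubert cells, Hecke algebras, and applications
to Casselman's problem, arXiv:1902.10101.

\bibitem{BSY} J.-P.~Brasselet, J.~Sch\"urmann and S.~Yokura,
Hirzebruch classes and motivic Chern classes for singular spaces,
J. Topol. Anal. 2 (2010).

\bibitem{BF} A.~Braverman and M.~Finkelberg,
Weyl modules and $q$-Whittaker functions, Math. Ann. 359 (2014).

\bibitem{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c,
Intersection cohomology of Drinfeld's compactifications,
Selecta Math. 8 (2002).

\bibitem{BFS} A.~Braverman, M.~Finkelberg and J.~Shiraishi,
Macdonald polynomials, Laumon spaces and perverse coherent sheaves,
Contemp. Math. 610 (2014).

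\bibitem{BMO} A.~Braverman, D.~Maulik and A.~Okounkov,
Quantum cohomology of the Springer resolution, Adv. Math. 227 (2011).

\bibitem{CCCL} K.~F.~Chan, K.~Chan, C.~H.~Chow and C.~H.~E.~Lam,
Iwahori--Coulomb branches, stable envelopes, and quantum cohomology of
cotangent bundles of flag varieties, arXiv:2601.19691.

\bibitem{Ch} I.~Cherednik,
Quantum Knizhnik--Zamolodchikov equations and affine root systems,
Comm. Math. Phys. 150 (1992).

\bibitem{FRW} L.~M.~Feh\'er, R.~Rim\'anyi and A.~Weber,
Motivic Chern classes and $K$-theoretic stable envelopes, arXiv:1802.01503.

\bibitem{FFKM} B.~Feigin, M.~Finkelberg, A.~Kuznetsov and I.~Mirkovi\'c,
Semi-infinite flags II. Local and global intersection cohomology of
quasimaps' spaces, Amer. Math. Soc. Transl. Ser.~2, 194 (1999).

\bibitem{GL} A.~Givental and Y.-P.~Lee,
Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and
quantum groups, Invent. Math. 151 (2003).

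\bibitem{Ka1} S.~Kato,
Demazure character formula for semi-infinite flag varieties,
Math. Ann. 371 (2018).

\bibitem{Ka2} S.~Kato,
Frobenius splitting of Schubert varieties of semi-infinite flag manifolds,
Forum Math. Pi 9 (2021).

\bibitem{Mac} I.~G.~Macdonald,
Affine Hecke Algebras and Orthogonal Polynomials,
Cambridge University Press, 2003.

\bibitem{MNS1} L.~C.~Mihalcea, H.~Naruse and C.~Su,
Left Demazure--Lusztig operators on equivariant (quantum) cohomology and
$K$-theory, Int. Math. Res. Not. (2022).

\bibitem{MNS2} L.~C.~Mihalcea, H.~Naruse and C.~Su,
Chevalley formulae for the motivic Chern classes of Schubert cells and for
the stable envelopes, arXiv:2312.17200.

\bibitem{Mo} K.~Motegi,
Type $B$- and $C$- trigonometric weight functions, arXiv:2610.15344.

\bibitem{Ne} A.~Negu\c t,
Laumon spaces and the Calogero--Sutherland integrable system,
Invent. Math. 178 (2009).

\bibitem{Ok} A.~Okounkov,
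Lectures on $K$-theoretic computations in enumerative geometry,
IAS/Park City Math. Ser. 24 (2017).

\bibitem{RTV} R.~Rim\'anyi, V.~Tarasov and A.~Varchenko,
Trigonometric weight functions as $K$-theoretic stable envelope maps for
the cotangent bundle of a flag variety, J. Geom. Phys. 94 (2015).

\bibitem{St} J.~V.~Stokman,
Quantum affine Knizhnik--Zamolodchikov equations and quantum spherical
functions, I, Int. Math. Res. Not. (2011).

\bibitem{SV} J.~V.~Stokman and B.~Vlaar,
Koornwinder polynomials and the XXZ spin chain,
J. Approx. Theory 197 (2015).

\bibitem{Ta} T.~Tanisaki,
Hodge modules, equivariant $K$-theory and Hecke algebras,
Publ. RIMS 23 (1987).

\bibitem{TV} V.~Tarasov and A.~Varchenko,
Geometry of $q$-hypergeometric functions, quantum affine algebras and
elliptic quantum groups, Ast\'erisque 246 (1997).

\end{thebibliography}

\end{document}
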